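# Hartshorne's conjecture for arithmetically Cohen–Macaulay varieties of large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth arithmetically Cohen–Macaulay subvariety of projective space, of codimension $c\ge2$ and dimension at least $(c-1)4^c$, is a complete intersection. The bound does not depend on the degree, the number of equations or the characteristic. Such a bound was previously known only in codimension at most three. We also prove a local version, and a version that assumes only the vanishing of cohomology in a middle range of degrees.

## 1. Introduction

Hartshorne [H] conjectured that a smooth subvariety $X\subset\mathbb P^N$ of dimension $n$ and codimension $c$ is a complete intersection if $n>2c$. He also proposed a version for isolated singularities [H, Conjecture 5.1]. Even the asymptotic form of the conjecture, with $2c$ replaced by any function of $c$, is open.

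A complete intersection is arithmetically Cohen–Macaulay (ACM), meaning that its homogeneous coordinate ring is Cohen–Macaulay. So the conjecture has two halves: $X$ should be ACM, and an ACM variety of small codimension should be a complete intersection. This paper settles the asymptotic form of the second half in every codimension.

### Previous results

For ACM local complete intersections the following was known.

* If $c=2$ and $n\ge4$, then $X$ is a complete intersection, by the Hilbert–Burch theorem (see Peskine–Szpiro [PS]). For subcanonical varieties of codimension two, Evans and Griffith [EG] weakened ACM to projective normality.
* If $c=3$, $n\ge7$ and $X$ is arithmetically Gorenstein, the same conclusion follows from the Pfaffian theorem of Buchsbaum and Eisenbud [BE]. For smooth complex ACM varieties in this range, the Gorenstein condition follows from the Barth–Larsen theorem [L].
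* Huneke and Ulrich [HU] extended these bounds to ideals in the linkage class of a complete intersection.

These results rest on structure theorems or on linkage. To my knowledge, no bound depending only on $c$ was known for any $c\ge4$, even for smooth arithmetically Gorenstein varieties over $\mathbb C$.

The general criteria in arbitrary codimension restrict further invariants. These are the degree ([H], [BEL], [ESS], and recently [P]), the number of equations (Faltings [F]), or the degrees of the equations ([BEL], Ionescu–Russo [IR]).

### New results

For $c\ge2$ put
$$
\kappa_c=\begin{cases}4^{c-1}+2^{c-1}&\text{in characteristic $0$ or greater than $2^c$,}\\ 4^c&\text{otherwise.}\end{cases}
$$
For a local ring, the characteristic meant is that of the residue field.

**Theorem A.** *Let $X\subset\mathbb P^N$ be an ACM local complete intersection subscheme over any field, of codimension $c\ge2$ and dimension $n$. If $n\ge(c-1)\kappa_c$, then $X$ is a complete intersection.*

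This follows from a local theorem, which also holds in mixed characteristic.

**Theorem B.** *Let $(S,\mathfrak m)$ be a regular local ring, $I\subset\mathfrak m$ an ideal, $R=S/I$, and $c\ge2$.*

1. *Suppose $I_{\mathfrak p}$ is generated by a regular sequence of length $c$ for every prime $\mathfrak p\ne\mathfrak m$ containing $I$. If*
$$\dim R>\kappa_c\,(c-1+\dim R-\operatorname{depth}R),$$
*then $I$ is generated by a regular sequence.*
2. *If $R$ is Cohen–Macaulay and $I$ has height $c$, then every component of the non-complete-intersection locus of $R$ has codimension at most $(c-1)\kappa_c$ in $\operatorname{Spec}R$.*

The ACM hypothesis can be weakened further, so that not even projective normality is assumed. Write $H^i_*(E)=\bigoplus_jH^i(X,E(j))$. We say that $E$ *splits* if it is a direct sum of line bundles $\mathcal O_X(j)$.

**Theorem C.** *Let $X\subset\mathbb P^N$ be a local complete intersection of pure codimension $c\ge1$ and dimension $n$. Let $E$ be a vector bundle of rank $r\ge1$ on $X$, and let $s,t\ge0$ be integers with*
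$$H^i_*(E)=0\quad\text{for } s<i<n-t .$$
*If $n\ge\frac94(2^{c-1}r+1)^2(c+s+t)$, then $X$ is a complete intersection and $E$ splits. In characteristic zero the factor $\frac94$ can be omitted.*

Take $E=\mathcal O_X$, $K=\frac94(2^{c-1}+1)^2$, $\varepsilon=1/(4K)$ and $s=t=\lfloor\varepsilon n\rfloor$. Then for $n\ge2Kc$, the subscheme $X$ is a complete intersection if and only if $H^i_*(\mathcal O_X)=0$ for $\varepsilon n<i<(1-\varepsilon)n$. Thus, in every codimension, the asymptotic Hartshorne conjecture is equivalent to a vanishing statement.

We do not prove that vanishing statement, and our bound is exponential rather than the conjectured $n>2c$. The bound in Theorem A must grow with $c$: the Segre variety $\mathbb P^1\times\mathbb P^{c+1}\subset\mathbb P^{2c+3}$ is smooth and ACM, and is not a complete intersection for $c\geq 2$.

### The method and its sources

Our argument loosely resembles the proof of Madonna's splitting criterion [Ma] for rank two bundles without intermediate cohomology. He restricts the bundle to a subvariety on which it is an extension of known pieces, and shows that a numerical inequality forces splitting there. He then returns to the original variety using the absence of cohomology and the exterior square.

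We work with the minimal free resolution of $X$. Restricted to $X$ itself, the resolution is an iterated extension of shifted exterior powers of the conormal bundle. These have total rank $2^c$, however large the Betti numbers are. The ACM condition says that the resolution is short. We apply a Schur functor that makes the restricted complex exact away from the vertex of the cone. Unless $X$ is a complete intersection, the result is not exact at the vertex, and this bounds $n$.

Schur functors of complexes are classical [ABW], and their vanishing is used as a finiteness condition by Deligne [D]. Exterior powers of monads appear in the work of Mohan Kumar, Peterson and Rao [KPR]. Malaspina and Rao [MR] exploit a gap in the cohomology of a rank two bundle. Our treatment of small characteristic is modelled on J. Smith's use of $p$-integral idempotents of symmetric groups in homotopy theory [Ra, Appendix C].

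## 2. Preliminaries

Besides standard homological algebra, we use three published results.

**New Intersection Theorem** (Peskine–Szpiro, Hochster, Roberts; see [Ro]). *Let $R$ be a Noetherian local ring. If a complex $0\to G_\ell\to\dots\to G_0\to0$ of finite free $R$-modules is not exact and has homology of finite length, then $\dim R\le\ell$.*

**Hook length formula.** *Let $\chi_\lambda$ be the irreducible character of $\mathfrak S_q$ attached to a partition $\lambda$ of $q$. Then $q!/\chi_\lambda(1)$ is the product of the hook lengths of $\lambda$.*

Since $\chi_\lambda$ is integer valued, the central idempotent
$$
e_\lambda=\frac{\chi_\lambda(1)}{q!}\sum_{\sigma\in\mathfrak S_q}\chi_\lambda(\sigma)\,\sigma
$$
lies in $\mathbb Z_{(p)}[\mathfrak S_q]$ whenever no hook length of $\lambda$ is divisible by $p$.

The group $\mathfrak S_q$ acts on the $q$-th tensor power of a graded module or complex by permuting the factors, with the Koszul sign rule.

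**Hook theorem** (Berele–Regev [BR]; see also [D, §1]). *Let $V$ be a graded $\mathbb Q$-vector space whose even and odd parts have dimensions $a$ and $b$. Then $e_\lambda V^{\otimes q}\ne0$ if and only if $\lambda_{a+1}\le b$.*

Let $p$ be zero or a prime. For integers $a,b\ge0$ put
$$
\kappa(a,b)=\begin{cases}(a+1)(b+1)&\text{if $p=0$ or $p>a+b+1$,}\\[2pt] \frac9{16}(a+b+2)^2&\text{otherwise.}\end{cases}
$$
The first expression never exceeds the second.

**Lemma 1.** *There is a partition $\lambda$ with*
$$\lambda_{a+1}\ge b+1,\qquad \lambda_{a+2}\le b+1,\qquad|\lambda|\le\kappa(a,b),$$
*such that, if $p>0$, no hook length of $\lambda$ is divisible by $p$.*

*Proof.* If $p=0$ or $p>a+b+1$, take the rectangle with $a+1$ rows and $b+1$ columns. Its hook lengths are at most $a+b+1$.

Otherwise, write $p=u+v$ with $\{u,v\}=\{\lfloor p/2\rfloor,\lceil p/2\rceil\}$. For at least one of the two orderings,
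$$T:=v(a+1)+u(b+1)\le \tfrac p2(a+b+2).$$
Fix such an ordering. Let $\lambda$ be the Young diagram
$$\{(i,j): i,j\ge1,\ vi+uj\le T\},$$
where $i$ is the row index. It contains $(a+1,b+1)$ and does not contain $(a+2,b+2)$. This gives the first two inequalities.

The unit squares $[i-1,i]\times[j-1,j]$, for $(i,j)\in\lambda$, lie in a triangle of area $T^2/(2uv)$. Since $uv\ge2p^2/9$ for every prime $p$, we get $|\lambda|\le\frac9{16}(a+b+2)^2$.

Let a box $(i,j)$ have arm length $\alpha$, leg length $\beta$ and hook length $h=\alpha+\beta+1$. Since $(i,j+\alpha)\in\lambda$ and $(i+\beta+1,j)\notin\lambda$, we have $u\alpha<v(\beta+1)$, that is, $p\alpha<vh$. Symmetrically, $p\beta<uh$. If $h=mp$ for an integer $m$, then $\alpha\le vm-1$ and $\beta\le um-1$. Hence $h\le mp-1$, a contradiction. ∎

## 3. Jumps in the homology of a short complex

Let $(R,\mathfrak m,k)$ be a Noetherian local ring and let $p=\operatorname{char}k$. Let $G$ be a complex of finite free $R$-modules. We say $G$ has *length at most $\ell$* if it is concentrated in $\ell+1$ consecutive degrees. For a prime $\mathfrak p$ put
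$$
h_i(\mathfrak p)=\dim_{k(\mathfrak p)}H_i(G\otimes k(\mathfrak p)),\qquad h_+(\mathfrak p)=\sum_{i\text{ even}}h_i(\mathfrak p),\qquad h_-(\mathfrak p)=\sum_{i\text{ odd}}h_i(\mathfrak p).
$$

**Theorem 2.** *Let $G$ have length at most $\ell$, and let $a,b\ge0$. Suppose that*

* *$h_+(\mathfrak p)\le a$ and $h_-(\mathfrak p)\le b$ for all $\mathfrak p\neq\mathfrak m$;*
* *$h_+(\mathfrak m)>a$ and $h_-(\mathfrak m)>b$.*

*Then $\dim R\le\kappa(a,b)\,\ell$.*

The ranks of the modules $G_i$ do not enter the bound. For $a=b=0$ this is the New Intersection Theorem. For $\ell=1$ and $p=0$ it is the Eagon–Northcott bound on the height of a determinantal ideal.

*Proof.* Let $A=\mathbb Q$ if $p=0$, and $A=\mathbb Z_{(p)}$ otherwise. Then $R$ and all the fields $k(\mathfrak p)$ are $A$-algebras. Take $\lambda$ from Lemma 1 and put $q=|\lambda|$, so that $e_\lambda\in A[\mathfrak S_q]$. For a complex $C$ over an $A$-algebra, define
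$$\mathbb S(C)=e_\lambda\, C^{\otimes q}.$$
This is a direct summand of the complex $C^{\otimes q}$, and its formation commutes with base change. In particular, $\mathbb S(G)$ is a complex of finite free $R$-modules of length at most $q\ell$.

Let $L$ be a field that is an $A$-algebra. For a bounded complex $C$ of $L$-vector spaces, the Künneth isomorphism $H(C)^{\otimes q}\to H(C^{\otimes q})$ is $\mathfrak S_q$-equivariant. Taking the image of an idempotent commutes with homology. Hence
$$
H\big(\mathbb S(G)\otimes k(\mathfrak p)\big)\cong\mathbb S\big(H(G\otimes k(\mathfrak p))\big)\qquad\text{for every }\mathfrak p. \tag{1}
$$

Now let $V$ be a graded $L$-vector space with even and odd dimensions $a'$ and $b'$. Write $V=W\otimes_AL$ with $W$ a graded finite free $A$-module. Since $\mathbb S(W)$ is free over $A$,
$$\dim_L\mathbb S(V)=\operatorname{rank}_A\mathbb S(W)=\dim_{\mathbb Q}\mathbb S(W\otimes_A\mathbb Q).$$
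By the hook theorem,
$$
\mathbb S(V)\ne0\iff\lambda_{a'+1}\le b'. \tag{2}
$$

Apply this to $V=H(G\otimes k(\mathfrak p))$. If $\mathfrak p\ne\mathfrak m$, then $a'\le a$ and $b'\le b$, so
$$\lambda_{a'+1}\ge\lambda_{a+1}\ge b+1>b'.$$
By (1) and (2), $\mathbb S(G)\otimes k(\mathfrak p)$ is exact. A bounded complex of finite free modules over a local ring is exact if and only if its reduction to the residue field is exact. So $\mathbb S(G)_{\mathfrak p}$ is exact, and $\mathbb S(G)$ has homology of finite length.

If $\mathfrak p=\mathfrak m$, then $a'\ge a+1$ and $b'\ge b+1$, so
$$\lambda_{a'+1}\le\lambda_{a+2}\le b+1\le b'.$$
Thus $\mathbb S(G)$ is not exact. The New Intersection Theorem gives $\dim R\le q\ell\le\kappa(a,b)\ell$. ∎

**Corollary 3.** *Let $G$ have length at most $\ell$. Suppose $h_i(\mathfrak p)=h_i$ is independent of $\mathfrak p\ne\mathfrak m$ for each $i$. Put $a=\sum_{i\text{ even}}h_i$ and $b=\sum_{i\text{ odd}}h_i$. If $\dim R>\kappa(a,b)\ell$, then $h_i(\mathfrak m)=h_i$ for all $i$.*

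*Proof.* Since $\dim R>0$, there is a prime $\mathfrak p\ne\mathfrak m$. The ranks of the differentials can only drop from $\mathfrak p$ to $\mathfrak m$, so $h_i(\mathfrak m)\ge h_i$ for all $i$. Also
$$h_+(\mathfrak m)-h_-(\mathfrak m)=\sum_i(-1)^i\operatorname{rank}G_i=a-b.$$
If $h_i(\mathfrak m)>h_i$ for some $i$, it follows that both $h_+(\mathfrak m)>a$ and $h_-(\mathfrak m)>b$. This contradicts Theorem 2. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem B(1).** The hypothesis gives $\dim R>0$. So the minimal primes of $I$ differ from $\mathfrak m$ and have height $c$, and $\dim S=c+\dim R$. Let
$$0\to F_e\to\dots\to F_1\to F_0=S$$
be the minimal free resolution of $R$ over $S$. By the Auslander–Buchsbaum formula, $e=c+\dim R-\operatorname{depth}R$.

Consider the complex of free $R$-modules
$$G=\big(0\to F_e\otimes_S R\to\dots\to F_1\otimes_S R\to0\big),$$
placed in degrees $1,\dots,e$. It has length at most $e-1$.

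The map $F_1\to F_0$ vanishes modulo $I$. Therefore, for every prime $\mathfrak p\supset I$ and every $i\ge1$,
$$H_i(G\otimes k(\mathfrak p))=\operatorname{Tor}_i^{S_{\mathfrak p}}(R_{\mathfrak p},k(\mathfrak p)).$$
For $\mathfrak p\ne\mathfrak m$, the minimal resolution of $R_{\mathfrak p}$ is a Koszul complex on $c$ elements. So $h_i(\mathfrak p)=\binom ci$ for $i\ge1$. In the notation of Corollary 3,
$$a=2^{c-1}-1,\qquad b=2^{c-1}.$$

We have $a+b+1=2^c$ and $(a+1)(b+1)=4^{c-1}+2^{c-1}$. Also $\frac9{16}(2^c+1)^2\le4^c$, because $c\ge2$. Thus $\kappa(a,b)\le\kappa_c$, and the hypothesis gives $\dim R>\kappa(a,b)(e-1)$.

Corollary 3 now yields
$$\dim_k I/\mathfrak mI=h_1(\mathfrak m)=c.$$
So $I$ has height $c$ and is generated by $c$ elements. As $S$ is Cohen–Macaulay, they form a regular sequence. ∎

**Proof of Theorem B(2).** Let $\mathfrak p\supset I$ be minimal among the primes at which $R$ is not a complete intersection. The ring $R_{\mathfrak p}$ is Cohen–Macaulay. At every smaller prime containing $I$, the ideal $I$ is generated by a regular sequence, which has length $c$ because $I$ is unmixed. Part (1), applied to $S_{\mathfrak p}$, gives $\dim R_{\mathfrak p}\le(c-1)\kappa_c$. The constant does not increase on localizing, since $k(\mathfrak p)$ has characteristic zero or the same characteristic as $S/\mathfrak m$. ∎

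**Proof of Theorem A.** Let $S$ be the localization of $k[x_0,\dots,x_N]$ at the irrelevant ideal. Let $I=I_XS$, where $I_X$ is the saturated homogeneous ideal of $X$.

The map $\operatorname{Spec}S\setminus\{\mathfrak m\}\to\mathbb P^N$ is flat. Hence $I_{\mathfrak p}$ is generated by a regular sequence of length $c$ for every $\mathfrak p\ne\mathfrak m$ containing $I$. The ring $S/I$ is Cohen–Macaulay of dimension $n+1>(c-1)\kappa_c$. By Theorem B(1), $I$ is generated by $c$ elements. By the graded Nakayama lemma, $I_X$ is generated by $c$ forms. ∎

## 5. Proof of Theorem C

We first show that a gap in cohomology produces a short free complex. This is a version of Horrocks' construction of monads.

Let $(S,\mathfrak m,k)$ be a regular local ring, let $R=S/I$ have dimension $d\ge2$, and put $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. Assume that $I_{\mathfrak p}$ is generated by a regular sequence of length $c\ge0$ for all $\mathfrak p\in U$. Then $\dim S=c+d$. A free complex is *minimal* if its differential vanishes modulo $\mathfrak m$.

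**Lemma 4.** *Let $\mathcal E$ be a vector bundle on $U$. Suppose $0\le s\le d-2$, $t\ge0$, and $H^i(U,\mathcal E)=0$ for $s<i<d-1-t$. Then there is a minimal complex $F$ of finite free $S$-modules, concentrated in homological degrees $-s,\dots,c+t$, such that*

* *$H_0(F)=H^0(U,\mathcal E)$;*
* *$H_i(F)=0$ for $i>0$;*
* *$H_i(F)$ has finite length for $i<0$.*

*Proof.* Extend $\mathcal E$ to a finite $R$-module $M$. At each $\mathfrak p\in U$, the module $M_{\mathfrak p}$ is resolved over $S_{\mathfrak p}$ by a sum of Koszul complexes on $c$ elements. So $\operatorname{Ext}^j_S(M,S)$ has finite length for $j\ne c$. By local duality, $H^i_{\mathfrak m}(M)$ has finite length for $i<d$. Hence $H^0(U,\mathcal E)$ is finitely generated, and $H^i(U,\mathcal E)=H^{i+1}_{\mathfrak m}(M)$ has finite length for $1\le i\le d-2$.

Consider the truncation triangle, in cohomological indexing,
$$C=\tau^{\le s}R\Gamma(U,\mathcal E)\longrightarrow R\Gamma(U,\mathcal E)\longrightarrow D=\tau^{>s}R\Gamma(U,\mathcal E).$$
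The complex $C$ has finitely generated cohomology, in degrees $0,\dots,s$. Let $F$ be its minimal free resolution over $S$. Then $F$ has the stated homology, and $F_i=0$ for $i<-s$. It remains to show that $F_i=0$ for $i>c+t$.

Let $K$ be the Koszul complex on a regular system of parameters of $S$. It resolves $k$ and has length $c+d$. These parameters define an affine cover of $U$, whose Čech complex computes $R\Gamma(U,\mathcal E)$. On each summand of each term, one of the parameters acts invertibly. Hence $K\otimes R\Gamma(U,\mathcal E)$ is exact, and
$$K\otimes C\simeq (K\otimes D)[-1].$$

By hypothesis, $D$ has cohomology only in degrees $\ge d-1-t$. So $K\otimes C$ has cohomology only in degrees
$$\ge(d-1-t)-(c+d)+1=-c-t.$$
Since $F$ is minimal, $F_i\otimes k=H^{-i}(K\otimes C)$. This vanishes for $i>c+t$. ∎

**Proof of Theorem C.** Take $S$ and $I=I_XS$ as in the proof of Theorem A, and put $R=S/I$. Then $d=n+1$. Let $\mathcal E$ be the pullback of $E$ to $U$. The module $H^i(U,\mathcal E)$ is the localization of $H^i_*(E)$ at the irrelevant ideal. The numerical hypothesis implies $s\le n-1$, so Lemma 4 applies and gives a complex $F$.

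Put $G=F\otimes_SR$. It has length at most $c+s+t$. For $\mathfrak p\in U$, the complex $F_{\mathfrak p}$ is quasi-isomorphic to $\mathcal E_{\mathfrak p}\cong R_{\mathfrak p}^{\,r}$. Therefore
$$h_i(\mathfrak p)=r\binom ci\quad\text{for all } i,$$
where the binomial coefficient is zero outside $0\le i\le c$.

Thus $a=b=2^{c-1}r$. We have $\kappa(a,b)\le\frac94(2^{c-1}r+1)^2$, and $\kappa(a,b)=(2^{c-1}r+1)^2$ in characteristic zero. Corollary 3 and the minimality of $F$ give
$$\operatorname{rank}F_i=r\binom ci\quad\text{for all }i.$$

In particular $F_i=0$ for $i<0$. So $F$ is the minimal free resolution of $M=H^0(U,\mathcal E)$, and $M$ has $r$ generators.

The resulting surjection $R^r\to M$ is an isomorphism on $U$, where both modules are locally free of rank $r$. Its kernel therefore has finite length. Since $I_X$ is saturated, $R$ has positive depth, so the kernel is zero.

Thus $M\cong R^r$. By the graded Nakayama lemma, $H^0_*(E)$ is free over the homogeneous coordinate ring of $X$, so $E$ splits. Finally,
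$$r\cdot\dim_kI/\mathfrak mI=\operatorname{rank}F_1=rc.$$
Hence $I_X$ is generated by $c$ forms. ∎

## 6. A complement for bundles on projective space

When $c=0$, the determinant gives a better constant than Theorem 2 would.

**Proposition 5.** *Let $E$ be a vector bundle of rank $r\geq 1$ on $\mathbb P^n$, in characteristic zero or greater than $r$. Let $s,t\ge1$, and suppose $H^i_*(E)=0$ for $s<i<n-t$. If $n\ge r(s+t)$, then $E$ splits.*

For $r=2$ and $s=t=1$ this is contained in [KPR]. Malaspina and Rao [MR] proved that a rank two bundle on $\mathbb P^n$ with $n\ge4m$ splits if its intermediate cohomology is confined to the four degrees $1,m,n-m,n-1$. In characteristic other than two, Proposition 5 gives the same bound while allowing cohomology in all the degrees $1,\dots,m$ and $n-m,\dots,n-1$.

*Proof.* Apply Lemma 4 with $I=0$ and $d=n+1$ to get $F$ in degrees $-s,\dots,t$. Let $G=\bigwedge^rF$ be the image of the antisymmetrizing idempotent on $F^{\otimes r}$. It is a free complex in degrees $-rs,\dots,rt$.

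As in (1), the fibre of $G$ at each point of $U$ has one-dimensional homology, in degree zero. So $G|_U$ is quasi-isomorphic to a line bundle. That line bundle is trivial because $S$ is factorial.

The terms of $G$ are free, so $H^i_{\mathfrak m}(G)=0$ for $i<n+1-rt$. Since $n+1-rt\ge2$, the map $H^0(G)\to H^0(U,G)$ is surjective. A trivializing section therefore lifts to a map of complexes $S\to G$ that is a quasi-isomorphism on $U$.

The cone of this map has homology of finite length, and it has length at most $r(s+t)<n+1$. By the New Intersection Theorem it is exact. Hence $\bigwedge^r(F\otimes k)$ is one-dimensional.

The Euler characteristic of $F$ is $r$. So the even and odd parts of $F\otimes k$ have dimensions $r+b$ and $b$, for some $b\ge0$. The even part alone contributes $\binom{r+b}{r}$ to the dimension of $\bigwedge^r(F\otimes k)$, which forces $b=0$. Since $\operatorname{rank}F_0\ge r$, we get $F=F_0$. Thus $H^0_*(E)$ is free and $E$ splits. ∎
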